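\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{corol}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\newtheorem{conjecture}[teo]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{\bf\Large On the sharp exponent for unique continuation\\ in superlinear subelliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
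\maketitle

{\small\noindent{\bf Abstract.}
We study unique continuation from open sets for systems whose sub-Laplacian is bounded by the $p$-th power of the solution and of its horizontal gradient. On every real analytic strictly pseudoconvex CR manifold, the property holds when $p$ exceeds an explicit number $p_*=1.3231\ldots$ On every Heisenberg group $\Hn$, it fails when $1<p<p_*$. This yields unique continuation for pseudoharmonic maps which are constant on an open set. For $n\le 6$, it also removes the sign assumption from the nonexistence theorems for the CR Yamabe equation in starshaped domains and half-spaces of $\Hn$.

\medskip
\noindent{\bf Keywords.} Unique continuation; Sub-Laplacian; Heisenberg group; CR Yamabe equation; Nonexistence.

\medskip
\noindent{\bf MSC2020.} 35B60, 35H20, 35R03, 32V20.}

\section{Introduction and main results}

Let $(M,\theta)$ be a real analytic strictly pseudoconvex pseudohermitian manifold of dimension $2n+1\ge3$, with horizontal gradient $\nabla_b$ and sub-Laplacian $\Delta_b=\operatorname{div}\nabla_b$. This paper deals with the differential inequality
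\begin{equation}\label{ineq}
|\Delta_b u+V_1\nabla_b u+V_0u|\le C\,(|u|+|\nabla_b u|)^p\quad\text{in }\Omega .
\end{equation}
Here $\Omega\subset M$ is a domain, $u$ takes values in $\C^m$, the matrix coefficients $V_0,V_1$ are real analytic, and $p>1$.

The basic example is the Heisenberg group $\Hn=\C^n\times\R$. Its points are $\xi=(z,t)$ with $z=x+iy$, its dilations are $\delta_d\xi=(dz,d^2t)$, and its product is $\xi\circ\xi'=(z+z',t+t'+\frac12(x\cdot y'-y\cdot x'))$. We write
\[
X_j=\pa_{x_j}-\frac{y_j}2\pa_t,\quad X_{n+j}=\pa_{y_j}+\frac{x_j}2\pa_t,\quad \nabla_H=(X_1,\dots,X_{2n}),\quad \Delta_H=\sum_{i=1}^{2n}X_i^2 .
\]
A model equation covered by \eqref{ineq} is the CR Yamabe equation
\begin{equation}\label{yamabe}
-\Delta_Hu=|u|^{2/n}u .
\end{equation}

For the Euclidean Laplacian, the unique continuation property (UCP) of such equations follows by viewing the nonlinearity as a bounded potential. This is impossible for sub-Laplacians. Bony \cite{Bony} proved the UCP for H\"ormander sums of squares with analytic coefficients, but Bahouri \cite{Bahouri} showed that it fails for $\Delta_H+V$ with a smooth potential $V$, already in $\mathbb H^1$.

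The positive results known to us avoid this obstruction in one of two ways. Some impose an additional condition on the solution, such as a symmetry or a bound on its angular derivative; see Garofalo and Lanconelli \cite{GL90}, Garofalo and Rotz \cite{GR}, and the recent account in \cite{BG}. Others rest on the analyticity of solutions, which requires an analytic nonlinearity, as in \cite{TZ}. To our knowledge, the UCP for general solutions has remained open even for $\Delta_Hu=f(u)$ with $f$ smooth. We prove it here, and we find the exponent at which it breaks down.

By a solution of \eqref{ineq} we mean a function $u$ such that $u$ and $\nabla_bu$ are continuous, and the distribution $\Delta_bu$ is a function satisfying \eqref{ineq} almost everywhere.

\begin{defin}
Let $\sigma_*=0.9575\ldots$ be the positive root of $\sigma=\tanh2\sigma$. The \emph{threshold exponent} is
\[
p_*=\tanh\sigma_*\;\exp\Big(\frac{2}{\cosh 2\sigma_*}\Big)=1.3231\ldots
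\]
\end{defin}

\begin{teo}\label{main}
Let $p>p_*$. If a solution of \eqref{ineq} vanishes in a nonempty open subset of $\Omega$, then it vanishes in $\Omega$.
\end{teo}

The threshold depends neither on the manifold nor on its dimension, and it cannot be lowered.

\begin{teo}\label{sharp}
Let $n\ge1$ and $1<p<p_*$. There exist $m\ge1$, $d>0$ and $u\in C^\infty(\Hn;\C^m)$ such that
\[
|\Delta_Hu|\le|u|^p\ \text{ in }\{x_1<d\},\qquad u=0\ \text{ in }\{x_1\le0\},\qquad u\neq0\ \text{ in }\{0<x_1<d\}.
\]
\end{teo}

Since $p_*<4/3$, Theorem \ref{main} applies to several equations of CR geometry.

\begin{corol}\label{cor}
Let $\Omega$ be a domain of $M$.
\begin{enumerate}[(i)]
\item Let $f\in C^{1,1/3}_{\rm loc}(\R^m;\R^m)$. A solution of $\Delta_bu=f(u)$ which is constant in a nonempty open set is constant in $\Omega$.
\item The same holds for a smooth pseudoharmonic map from $\Omega$ into any smooth Riemannian manifold.
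\item Let $n\le6$, let $V$ be analytic and $h\in L^\infty_{\rm loc}(\Omega)$. A solution of $-\Delta_bu+Vu=h|u|^{2/n}u$ which vanishes in a nonempty open set vanishes in $\Omega$.
\end{enumerate}
\end{corol}

Pseudoharmonic maps are the critical points of the horizontal energy \cite{BDU}. Part (ii) is the subelliptic version of a theorem of Sampson \cite{Sampson}. The continuation arguments in \cite{CDRY,Dong} concern maps adapted to the Reeb foliation, for which the problem is elliptic.

Our last result concerns the Dirichlet problem for \eqref{yamabe}. Garofalo and Lanconelli \cite{GL92} ruled out \emph{nonnegative} solutions in bounded starshaped domains, assuming regularity up to the boundary; see also \cite{GV}. Lanconelli and Uguzzoni \cite{LU} and Uguzzoni \cite{U} ruled out nonnegative solutions in half-spaces. In the Euclidean case, unique continuation is what removes the sign assumption. In $\Hn$, sign-changing solutions in half-spaces remain possible profiles in the global compactness theorem of Palatucci, Piccinini and Temperini, who list their exclusion among the open problems in \cite[Section 1.1]{PPT}.

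Let $S^1_0(\Omega)$ be the completion of $C_c^\infty(\Omega;\R)$ in the norm $\|\nabla_Hu\|_{L^2}$.

\begin{teo}\label{nonex}
Let $n\le6$. Let $\Omega\subset\Hn$ be a half-space of $\R^{2n+1}$, or a bounded $C^1$ domain with $\delta_d\Omega\subset\Omega$ for $0<d<1$. Then the only weak solution $u\in S^1_0(\Omega)$ of \eqref{yamabe} is $u=0$.
\end{teo}

No assumption is made on the sign of $u$ or on its behavior at characteristic points. The restriction $n\le6$ is the inequality $1+2/n>p_*$. We do not settle the case $n\ge7$, see Section \ref{sec open}.

A superlinear right-hand side is much smaller than the solution wherever the solution is small. This mechanism was used by Caffarelli and Friedman \cite{CF}, and for elliptic systems in \cite{MNS}. For a sub-Laplacian the resulting gain competes with an exponential loss in the weighted linear estimates, and $p_*$ is the exponent at which the two balance.

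In Section \ref{sec model} we compute this balance for the ordinary differential equations obtained by separating variables, and we prove Theorem \ref{sharp}. In Section \ref{sec general} we transfer the estimate to a family of compact noncharacteristic hypersurfaces, along which no cutoff is needed, and we deduce Theorem \ref{main} and its applications. Section \ref{sec open} collects some limitations and questions.

\section{The model setting}\label{sec model}

In this section we replace $t$ by $t+x\cdot y/2$, so that $X_j=\pa_{x_j}$ and $X_{n+j}=\pa_{y_j}+x_j\pa_t$. Separating all the variables but $s=x_1$ in $\Delta_Hu=0$ leads to equations $w''=\tau^2\kappa_\zeta^2w$, where $\tau$ is a large parameter and
\[
\kappa_\zeta(s)=\sqrt{(\eta+\lambda s)^2+\mu^2},\qquad \zeta=(\eta,\lambda,\mu)\in\R^3 .
\]
We set
\[
h_\zeta(s)=1-\int_0^s\kappa_\zeta,\qquad \phi(s)=e^{-s}.
\]
The growing solution which equals $e^{-\tau}$ at the origin has size about $e^{-\tau h_\zeta}$. It will be compared with a bound $e^{-\tau\phi}$ for $u$, and with the bound $e^{-p\tau\phi}$ for the right-hand side.

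\begin{lem}\label{curves}
We have $1.31<p_*<1.33$, and the following hold.
\begin{enumerate}[(i)]
\item For every $\zeta\in\R^3$ there is $s_\zeta\ne0$ such that $h_\zeta(s_\zeta)<\phi(s_\zeta)$, and $h_\zeta\le p_*\phi$ between $0$ and $s_\zeta$.
\item There are $\lambda_*>1$ and $s_-<0<s_+$ such that $h_\zeta(s_\pm)=p_*\phi(s_\pm)$ for $\zeta=(1,-\lambda_*,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda\ge0$ let $R_\lambda(s)=e^s\big(1-\int_0^s|1-\lambda y|\,\dd y\big)$, and let $M_-(\lambda)$ and $M_+(\lambda)$ be its maxima on $s\le0$ and on $s\ge0$. Note that $R_\lambda(s)<1$ for $|s|$ large.

For $s\le0$ we have $R_\lambda(s)=e^s(1-s+\lambda s^2/2)$, so $M_-$ is nondecreasing. If $\lambda>1$, the maximum is attained at $s=2/\lambda-2$, and
\[
M_-(\lambda)=(2\lambda-1)e^{2/\lambda-2}.
\]
Still for $\lambda>1$, the function $R_\lambda$ increases on $[0,1/\lambda]$. For $k=\lambda s-1\ge0$ we have $R_\lambda'=e^s\big(1-\frac{1+k^2}{2\lambda}-k\big)$. Hence the maximum on $s\geq0$ is attained when $\lambda=\frac{1+k^2}{2(1-k)}$, and
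\[
M_+(\lambda)=k\exp\Big(2\,\frac{1-k^2}{1+k^2}\Big).
\]
The map $k\mapsto\lambda$ is an increasing bijection from $(\sqrt2-1,1)$ onto $(1,\infty)$. On this interval $\frac{\dd}{\dd k}\log M_+=\frac1k-\frac{8k}{(1+k^2)^2}<0$, so $M_+$ is decreasing. Writing $k=\tanh\sigma$, we find
\[
\frac{M_-}{M_+}=\frac{1+k}{1-k}\exp\Big(-\frac{4k}{1+k^2}\Big)=\exp(2\sigma-2\tanh2\sigma).
\]
Let $\lambda_*$ correspond to $\sigma=\sigma_*$. Then $M_-(\lambda_*)=M_+(\lambda_*)=p_*$, which gives (ii). By monotonicity, $p_*$ lies between $M_-(3)=1.317\ldots$ and $M_+(3)=1.325\ldots$

We turn to (i). If $\kappa_\zeta(0)\ne1$, then $h_\zeta-\phi$ has a simple zero at the origin, and a small $s_\zeta$ of the appropriate sign works. If $\kappa_\zeta(0)=1$, the triangle inequality gives $\kappa_\zeta(s)\le\big|1-|\lambda|s\big|$ for $s\le0$, and the opposite inequality for $s\ge0$. Therefore $h_\zeta/\phi\le R_{|\lambda|}$ on $\R$. It suffices to take $s_\zeta$ large and negative when $|\lambda|\le\lambda_*$, and large and positive otherwise.
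\end{proof}

Part (ii) provides a mode which can be switched on at $s_-$ and off at $s_+$, with an error of size $e^{-p_*\tau\phi}$. We superpose such modes, as in the classical constructions of Cohen and Pli\'s; see \cite[Section 13.6]{Hormander}.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\kappa$ and $h$ correspond to $\zeta=(1,-\lambda_*,0)$. Let $v_\tau$ solve
\[
v''=\big(\tau^2\kappa^2+(n-1)\lambda_*\tau\big)v\ \text{ on }[s_-,s_+],\qquad v(s_-)=e^{-\tau h(s_-)},\quad v'(s_-)=\tau\kappa(s_-)v(s_-).
\]
Both $v_\tau$ and $v_\tau'$ are positive, and $g=v_\tau'/(\tau v_\tau)$ satisfies $g'=\tau(\kappa^2-g^2)+(n-1)\lambda_*$. Where $|g-\kappa|=\vartheta>0$, the first term has modulus at least $\tau\vartheta^2$ and the sign of $\kappa-g$. Since $\kappa$ is Lipschitz, it follows that $g\to\kappa$ uniformly as $\tau\to\infty$. Consequently
\begin{equation}\label{wkb}
v_\tau=e^{-\tau(h+o(1))},\qquad |v_\tau^{(j)}|\le C_j\tau^jv_\tau,\qquad\text{uniformly on }[s_-,s_+].
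\end{equation}

To treat the remaining variables, define $\Upsilon=(\Upsilon_0,\Upsilon_1):\R^2\to\C^2$ by
\[
\Upsilon_j(x,y)=\sum_{l\equiv j\ (\mathrm{mod}\ 2)}e^{2ily}e^{-(x+2l)^2/2}.
\]
Then $(\pa_x^2+(\pa_y+ix)^2)\Upsilon=-\Upsilon$. The function $\Upsilon$ is bounded, and its derivatives grow polynomially. Isolating a term with $|x+2l|\le1$ gives $|\Upsilon|\ge e^{-1/2}-2(e^{-9/2}+e^{-49/2}+\cdots)>1/2$.

Fix $\eps>0$ with $p(1+2\eps)<p_*-2\eps$. Choose $\beta>0$ small, with $s_-+\beta<0<\beta<s_+-\beta$, and then $a>|s_-|$ large, so that $\phi_a(s)=(1+s/a)^{-a}$ satisfies
\begin{equation}\label{choice}
h\le(1+\eps)\phi_a\ \text{ on }[0,\beta],\qquad h\ge(p_*-\eps)\phi_a\ \text{ on }[s_-,s_-+\beta]\cup[s_+-\beta,s_+].
\end{equation}
This is possible by Lemma \ref{curves}(ii), since $\phi_a\to\phi$ locally uniformly. Take $\chi\in C_c^\infty(s_-,s_+)$ equal to $1$ on $[s_-+\beta,s_+-\beta]$. For $k\ge1$ put
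\[
d_k=(1+\beta/a)^{-k},\quad K_k=a/d_k,\quad\tau_k=d_k^{-a},\quad\lambda_k=\lambda_*K_k^2\tau_k,\quad\eta_k=-\lambda_kd_k-K_k\tau_k,
\]
and, with $s=K_k(x_1-d_k)$,
\[
u_k=\chi(s)\,v_{\tau_k}(s)\,e^{i(\eta_ky_1+\lambda_kt)}\bigotimes_{j=2}^n\Upsilon\big(\sqrt{\lambda_k}\,x_j,\sqrt{\lambda_k}\,y_j\big)\in\C^{2^{n-1}}.
\]
We have $\eta_k+\lambda_kx_1=K_k\tau_k(\lambda_*s-1)$, so $\Delta_Hu_k=0$ where $\chi$ is locally constant. Moreover $x_1^{-a}=\tau_k\phi_a(s)$, and the interval $0\le s\le\beta$ corresponds to $d_k\le x_1\le d_{k-1}$. By \eqref{wkb} and \eqref{choice}, as $k\to\infty$,
\[
|u_k|\ge e^{-(1+2\eps)x_1^{-a}}\ \text{ for }d_k\le x_1\le d_{k-1},\qquad |\Delta_Hu_k|\le o(1)\,e^{-(p_*-2\eps)x_1^{-a}}\ \text{ for }x_1>0 .
\]

There is $m_0$ such that $u_k$ and $u_{k'}$ have disjoint supports when $|k-k'|\ge m_0$. Let $u$ consist of $m_0$ blocks, the $j$-th being the sum of the $u_k$ with $k\equiv j$ (mod $m_0$). Since $h\ge h(s_+)>0$ on $[s_-,s_+]$, and each derivative costs a power of $\tau_k$, the function $u$ is smooth across $x_1=0$. For small $x_1>0$, the last two estimates give $u\neq0$ and $|\Delta_Hu|\le|u|^p$.
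\end{proof}

Part (i) of Lemma \ref{curves} leads to an estimate in the opposite direction. We state it in a form which tolerates small perturbations of the equation.

\begin{lem}\label{ode}
Let $p>p_*$. There exist $A,C\ge1$ and $\gamma,\eps\in(0,1)$, depending only on $p$, with the following property. Let $\tau\ge1$ and $\zeta\in\R^3$. Let $\cK(s)$, $s\in I=[-A,A]$, be a continuous family of nonnegative Hermitian matrices, of any size, such that in operator norm
\begin{equation}\label{close}
|\cK(s)-\kappa_\zeta(s)|\le\eps(1+|\zeta|).
\end{equation}
Suppose that $w\in H^1(I)$ and $g_0,g_1,g_2,F\in L^2(I)$, with $F\geq0$, satisfy
\begin{equation}\label{odeeq}
w''-\tau^2\cK^2w=g_0+g_1'+\tau\cK g_2,\qquad |g_0|+|g_1|+|g_2|\le\eps E+F,
\end{equation}
where $E=(|w|^2+|w'|^2+\tau^2|\cK w|^2)^{1/2}$. Then
\begin{equation}\label{odeest}
\int_{-\gamma}^{\gamma}|w|^2\le Ce^{-2(1+\gamma)\tau}\int_I\big(e^{2\tau\phi}E^2+e^{2p\tau\phi}F^2\big).
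\end{equation}
\end{lem}

\begin{proof}
We first reduce to two cases. If the statement holds for one value $\zeta_0$, then it holds for all $\zeta$ near $\zeta_0$ with $\eps$ replaced by $\eps/2$, because $\zeta$ enters only through \eqref{close}. The statement also remains true when $A,C$ increase and $\gamma,\eps$ decrease. By compactness, it is enough to prove it for all large $|\zeta|$ with uniform constants, and for each fixed $\zeta$ with constants depending on $\zeta$.

\smallskip
\emph{Step 1: a weighted inequality of Agmon type \cite{Agmon}.} Let $J\subset I$ be an interval, $\vartheta\in(0,1)$, and let $0\le\chi\le1$ be a smooth function with compact support in the interior of $J$. Assume that a Lipschitz function $\Psi$ satisfies
\begin{equation}\label{adm}
\begin{gathered}
|\Psi'|\le(1-\vartheta)\cK\ \text{ and }\ \Psi\le p\phi\ \text{ on }J,\qquad \Psi\le\phi\ \text{ on }\operatorname{supp}\chi',\\
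\chi=1\ \text{ and }\ \Psi\ge1+\gamma\ \text{ on }[-\gamma,\gamma].
\end{gathered}
\end{equation}
We claim that \eqref{odeest} holds, with $\eps$ and $C$ depending only on $J,\vartheta,\chi$.

Put $\Phi=\chi e^{\tau\Psi}$ and, with norms in $L^2(J)$,
\[
I_1=\|(\Phi w)'\|,\qquad I_2=\tau\|\Phi\cK w\|,\qquad I_3=\|\chi'e^{\tau\Psi}w\|,\qquad S=I_1+I_2+I_3 .
\]
Then $\|\Phi'w\|\le(1-\vartheta)I_2+I_3$, and $\|\Phi w\|\le|J|I_1$ by the Poincar\'e inequality. Hence $\|\Phi E\|\le CS$. We test \eqref{odeeq} with $\Phi^2w$, using
\[
(\Phi^2w)'=\Phi\big((\Phi w)'+\Phi'w\big),\qquad\operatorname{Re}\langle w',(\Phi^2w)'\rangle=|(\Phi w)'|^2-|\Phi'w|^2 .
\]
The result is
\[
I_1^2+I_2^2-\big((1-\vartheta)I_2+I_3\big)^2\le C\eps S^2+C\|\Phi F\|S .
\]
For small $\eps$ this gives $\|\Phi w\|\le C(I_3+\|\Phi F\|)$, and the claim follows from \eqref{adm}.

\smallskip
\emph{Step 2: large $|\zeta|$.} Fix $\gamma<1/3$ with $1+\gamma\le pe^{-3\gamma}$. Let $J=[-1,3\gamma]$, $\vartheta=1/2$, and $\chi=1$ on $[-1/2,2\gamma]$. By \eqref{close} we have $\cK\ge\underline\kappa:=(\kappa_\zeta-\eps(1+|\zeta|))_+$. Since $\zeta\mapsto\int_\gamma^{2\gamma}\kappa_\zeta$ is a norm on $\R^3$, we have $\int_\gamma^{2\gamma}\underline\kappa\ge4$ for $\eps$ small and $|\zeta|$ large. Define $\Psi=1+\gamma$ on $[-1,\gamma]$, and $\Psi'=-\underline\kappa/2$ on $[\gamma,3\gamma]$. Then $\Psi\le0$ on $[2\gamma,3\gamma]$, and \eqref{adm} holds.

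\smallskip
\emph{Step 3: fixed $\zeta$ with $s_\zeta>0$.} Let $J=[-1,s_\zeta]$ and
\[
\Psi(s)=1+\vartheta-(1-\vartheta)\int_0^{\max\{s,0\}}(\kappa_\zeta-\vartheta)_+ .
\]
As $\vartheta\to0$, this function tends uniformly to $1$ on $[-1,0]$ and to $h_\zeta$ on $[0,s_\zeta]$. By Lemma \ref{curves}(i), for small $\vartheta$ we have $\Psi<p\phi$ on $J$, and $\Psi<\phi$ at both endpoints. Also $\Psi(0)>1$, and $|\Psi'|\le(1-\vartheta)\cK$ as soon as $\eps(1+|\zeta|)\le\vartheta$. Thus \eqref{adm} holds for suitable $\chi$ and $\gamma$.

\smallskip
\emph{Step 4: fixed $\zeta$ with $s_\zeta<0$.} Here we integrate from the left. Let $\Psi(s)=h_\zeta(s)+\vartheta-2\vartheta s$. By Lemma \ref{curves}(i), we can fix $\vartheta>0$ and then $\gamma<|s_\zeta|/2$ so small that
\begin{equation}\label{adm2}
\Psi\le p\phi\ \text{ on }[s_\zeta,\gamma],\qquad\Psi\le\phi\ \text{ on }[s_\zeta,s_\zeta+\gamma],\qquad\Psi\ge1+\gamma\ \text{ on }[-\gamma,\gamma].
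\end{equation}
Put $a=\kappa_\zeta+\vartheta$, so that $\cK\le a$ for small $\eps$. The function $y=w'-g_1$ belongs to $H^1$, and $y'=\tau^2\cK^2w+g_0+\tau\cK g_2$. Let $Z=(|y|^2+\tau^2a^2|w|^2)^{1/2}$. For $\eps\le1/2$ we have $E\le C(Z+F)$ and $Z\le C\tau(E+F)$. Therefore
\[
ZZ'\le2\tau^2a^2|y||w|+CZ^2+C\tau Z(\eps E+F)\le(\tau a+C\eps\tau+C)Z^2+C\tau ZF .
\]
If $C\eps\le\vartheta$, then $(e^{\tau\Psi}Z)'\le Ce^{\tau\Psi}Z+C\tau e^{\tau\Psi}F$, because $\Psi'=-a-\vartheta$. We apply Gronwall's lemma and average over the initial point in $[s_\zeta,s_\zeta+\gamma]$. For $|s|\le\gamma$, \eqref{adm2} gives
\[
\tau\vartheta e^{(1+\gamma)\tau}|w(s)|\le e^{\tau\Psi(s)}Z(s)\le C\tau\int_{s_\zeta}^{\gamma}\big(e^{\tau\phi}E+e^{p\tau\phi}F\big),
\]
which implies \eqref{odeest}.
\end{proof}

\section{UCP above the threshold and its applications}\label{sec general}

We return to the original coordinates of $\Hn$ and fix $p>p_*$. After a change of variables, \eqref{ineq} will take the form
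\begin{equation}\label{local}
|Pu|\le C(|u|+|\nabla_Hu|)^p,\qquad Pu=\Delta_Hu+\sum_{i,j}X_i(a_{ij}X_ju)+\sum_ic_iX_iu+c_0u ,
\end{equation}
where $a_{ij}=a_{ji}$ are real scalars and $c_0,\dots,c_{2n}$ are matrices. For a large $R$ and a small $\eps_0$ to be chosen, we assume that
\begin{equation}\label{small}
a_{ij},\,c_i\ \text{ extend holomorphically to }\{\xi\in\C^{2n+1}:\max_l|\xi_l|<R\},\ \text{ with norm at most }\eps_0 .
\end{equation}
Let $B_d(\xi)$ denote Carnot--Carath\'eodory balls. We shall use the standard interior estimate \cite{FS,RS}
\begin{equation}\label{interior}
|u(\xi)|+d\,|\nabla_Hu(\xi)|\le C\big(d^{-n-1}\|u\|_{L^2(B_d(\xi))}+d^2\|Pu\|_{L^\infty(B_d(\xi))}\big),
\end{equation}
which holds uniformly for $\xi$ in a compact set and small $d$.

\subsection{Separation of variables on tubes}

Put $\rho=|z|^2/4$. Let $\Theta=\sum_j(x_j\pa_{y_j}-y_j\pa_{x_j})$ be the generator of the rotations $z\mapsto e^{is}z$, and let $\Delta_S$ be the Laplacian of $S^{2n-1}$. From $\Delta_H=\Delta_z+\rho\pa_t^2+\Theta\pa_t$ we get
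\begin{equation}\label{maass}
\rho^{1+n/2}\Delta_H\,\rho^{-n/2}=\rho^2\pa_\rho^2+\Big(\rho\pa_t+\frac\Theta2\Big)^2+\frac{\Delta_S-\Theta^2}{4}+\frac{n(2-n)}4 .
\end{equation}
The first two terms are the Laplacian of the hyperbolic metric $(\dd\rho^2+\dd t^2)/\rho^2$, with every vector field $Y$ replaced by $Y+\frac12\mathbf a(Y)\Theta$, where $\mathbf a=\dd t/\rho$. These lifted fields are horizontal, since
\[
\sum_j(x_jX_j+y_jX_{n+j})=2\rho\pa_\rho,\qquad\sum_j(x_jX_{n+j}-y_jX_j)=2\rho\pa_t+\Theta .
\]

Let $(r,\alpha)$ be geodesic polar coordinates of the hyperbolic plane about $(\rho,t)=(1,0)$, oriented so that the area form $\dd\mathbf a$ equals $\sinh r\,\dd r\wedge\dd\alpha$. Then $\mathbf a=(\cosh r-1)\dd\alpha+\dd G$ for a real analytic function $G$. We define $\omega\in S^{2n-1}$ by $z=2\sqrt\rho\,e^{iG/2}\omega$, and we use $(r,\alpha,\omega)$ as coordinates. The \emph{tubes}
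\[
T_s=\{\xi\in\Hn:\ z\ne0,\ r\le s\}
\]
are compact neighborhoods of the sphere $\{|z|=2,\ t=0\}$.

For $r>0$ the horizontal distribution is spanned by
\[
\pa_r,\qquad D=\frac1{\sinh r}\Big(\pa_\alpha+\frac{\cosh r-1}2\,\Theta\Big),\qquad S_1,\dots,S_{2n}.
\]
Here $S_l$ is the field on $S^{2n-1}$ obtained by projecting the $l$-th coordinate vector of $\R^{2n}$ onto $(\C\omega)^\perp$. One has $\sum_lS_l^*S_l=\Theta^2-\Delta_S$ and $S_l^*=-S_l+(2n-2)\omega_l$. With $\Gamma=\rho^{n/2}(\sinh r)^{1/2}$, formula \eqref{maass} becomes
\begin{equation}\label{separated}
\rho\,\Gamma\Delta_H\Gamma^{-1}=\pa_r^2-\Lambda(r)^2+q(r),\qquad\Lambda(r)=\Big(-D^2+\frac14\sum_lS_l^*S_l\Big)^{1/2},
\end{equation}
where $q$ is smooth for $r>0$.

The operators $\Lambda(r)$ are simultaneously diagonal in $\cH=L^2(S^1\times S^{2n-1};\C^m)$. For $\nu=(\ell,j_1,j_2)$, let $\cH_\nu$ consist of the functions $e^{i\ell\alpha}Y(\omega)$, where $Y$ is a $\C^m$-valued spherical harmonic of bidegree $(j_1,j_2)$; see \cite{Folland}. These spaces are finite dimensional, and $\cH$ is their orthogonal sum. We denote the projections by $\Pi_\nu$, with $\Pi_\nu=0$ for the indices $\nu\in\Z^3$ which do not occur. On $\cH_\nu$ we have $\Theta=i(j_1-j_2)$ and $-\Delta_S=(j_1+j_2)(j_1+j_2+2n-2)$. Hence $\Lambda(r)=(\beta_\nu(r)^2+\mu_\nu^2)^{1/2}$ there, with
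\begin{equation}\label{eigen}
\beta_\nu(r)=\frac{\ell+\frac12(j_1-j_2)(\cosh r-1)}{\sinh r},\qquad\mu_\nu=\Big(j_1j_2+\frac{n-1}2(j_1+j_2)\Big)^{1/2}.
\end{equation}

\begin{prop}\label{gain}
There exist $R,A,K_0\ge1$ and $\eps_0,\gamma>0$ with the following property. Assume \eqref{small}, and let $u$ solve \eqref{local} in a neighborhood of $T_3$. If $K\ge K_0$, $\tau\ge1$, $r_0\in[1,2]$, and
\begin{equation}\label{hyp}
|u|+|\nabla_Hu|\le\exp\big(-\tau e^{-K(r-r_0)}\big)\quad\text{for }|r-r_0|\le A/K,
\end{equation}
then
\[
|u|+|\nabla_Hu|\le CK^{n+2}e^{-(1+\gamma)\tau}\quad\text{for }r=r_0,
\]
where $C$ does not depend on $K,\tau,r_0$.
\end{prop}

\begin{proof}
Take $A,\gamma,\eps$ from Lemma \ref{ode}, with $\gamma$ so small that $pe^{-\gamma}\ge1+\gamma$. Put $L=2pe^A$. We assume $K_0\ge2A$, so that we work in the shell $1/2\le r\le3$. The remaining constants will be chosen in the order $\sigma$, $N$, $R$, $\eps_0$, $K_0$.

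\smallskip
\emph{Step 1: the action of the coefficients on the modes.} Let $\mathcal A$ be the algebra of polynomials in $\omega\in\R^{2n}$ with coefficients real analytic in $(r,\alpha)\in[1/2,3]\times S^1$. It contains $\rho$ and the coordinates $\xi_l$. Each $\Gamma X_i\Gamma^{-1}$ is a combination of $1,\pa_r,D,S_l$ with coefficients in $\mathcal A$. Commuting, we can also write $\rho\Gamma X_i\Gamma^{-1}$ as a combination of $1,\pa_r,D,S_l^*$ with coefficients in $\mathcal A$ placed on the right. Only finitely many elements of $\mathcal A$ are involved, and we fix $\sigma>0$ such that their Fourier coefficients in $\alpha$ are $O(e^{-2\sigma|\ell|})$.

Given $N\ge1$, define for $\nu\in\Z^3$ and for a family $Q(r)$ of operators on $\cH$
\[
|\nu|_*=\sigma|\ell|+N(|j_1|+|j_2|),\qquad\|Q\|_*=\sum_{\nu'\in\Z^3}e^{|\nu'|_*}\sup_{r,\nu}\|\Pi_{\nu+\nu'}Q(r)\Pi_\nu\| .
\]
This norm is submultiplicative and invariant under taking adjoints. For an index $\nu_0$, set $W=W_{\nu_0}=\sum_\nu e^{-|\nu-\nu_0|_*}\Pi_\nu$. By the triangle inequality,
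\begin{equation}\label{schur}
\|WQ\varphi\|\le\|Q\|_*\|W\varphi\|\qquad\text{for all }\varphi\in\cH\text{ and all }\nu_0 .
\end{equation}

Multiplication by $\omega_l$ changes the bidegree by one step. Thus the elements of $\mathcal A$ listed above have finite norm, for every $N$. If $R\ge2\max_l\|\xi_l\|_*$, then \eqref{small} and the Cauchy estimates give $\|a_{ij}\|_*,\|c_i\|_*\le2^{2n+1}\eps_0$. We also take $R$ so large that the polydisc contains $T_3$.

The fields $S_l$ change the bidegree by one step as well, while $D$ is diagonal. On $\cH_\nu$ we have $\|D\varphi\|\le\|\Lambda\varphi\|$ and $\|S_l\varphi\|\le2\|\Lambda\varphi\|$. So each of $D,S_l$ has the form $Q\Lambda$ with $\|Q\|_*<\infty$, and each of $D,S_l^*$ has the form $\Lambda Q$. Therefore
\begin{equation}\label{fields}
\Gamma X_i\Gamma^{-1}=Q_0+Q_1\pa_r+Q_2\Lambda,\qquad\rho\Gamma X_i\Gamma^{-1}=\widetilde Q_0+\pa_r\widetilde Q_1+\Lambda\widetilde Q_2,
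\end{equation}
with all the norms bounded by a constant $C_N$.

Let $v=\Gamma u$ and $f=\rho\Gamma Pu$. By \eqref{separated}, \eqref{schur} and \eqref{fields},
\begin{gather}
\pa_r^2v-\Lambda^2v=G_0+\pa_rG_1+\Lambda G_2,\label{eqv}\\
\sum_{i=0}^2\|WG_i\|\le C_N\eps_0\big(\|Wv\|+\|W\pa_rv\|+\|W\Lambda v\|\big)+C\|Wv\|+\|Wf\| .\label{estG}
\end{gather}
Put $s=K(r-r_0)$ and $\mathbf v=(v,K^{-1}\pa_rv,K^{-1}\Lambda v)$. Testing against finite sums of modes shows that $\|\Lambda v\|^2\le\|Dv\|^2+\frac14\sum_l\|S_lv\|^2$. Since $\pa_r,D,S_l$ are horizontal, \eqref{hyp} and \eqref{local} yield
\begin{equation}\label{sizes}
\|\mathbf v\|\le Ce^{-\tau\phi(s)},\qquad\|f\|\le Ce^{-p\tau\phi(s)}\qquad\text{for }|s|\le A .
\end{equation}

\smallskip
\emph{Step 2: comparison with the model.} Fix $\nu_0=(\ell,j_1,j_2)$ with $\cH_{\nu_0}\neq0$. Let $\Pi$ be the sum of the $\Pi_\nu$ with $|\nu-\nu_0|_*\le L\tau$. Let $\cK(s)$ be the restriction of $\Lambda(r_0+s/K)/(K\tau)$ to the range of $\Pi$, and set
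\[
\zeta=(\eta,\lambda,\mu)=\frac1{K\tau}\Big(\beta_{\nu_0}(r_0),\ \frac{\beta'_{\nu_0}(r_0)}K,\ \mu_{\nu_0}\Big).
\]
In this step the constants depend only on $n,A,L,\sigma$. By \eqref{eigen} we have $\beta_{\nu_0}'+\beta_{\nu_0}\coth r=(j_1-j_2)/2$ and $\min\{j_1,j_2\}\le\mu_{\nu_0}$. Hence
\[
|\ell|+j_1+j_2\le CK^2\tau|\zeta|,
\]
and the same bound holds for $|\beta_{\nu_0}''|$. Taylor's formula gives, for $|s|\le A$,
\[
\Big|\frac{\beta_{\nu_0}(r_0+s/K)}{K\tau}-(\eta+\lambda s)\Big|\le\frac{C|\zeta|}K .
\]
If $|\nu-\nu_0|_*\le L\tau$, then $|\beta_\nu-\beta_{\nu_0}|\le C\tau$, and
\[
|\mu_\nu-\mu_{\nu_0}|^2\le|\mu_\nu^2-\mu_{\nu_0}^2|\le\frac{L\tau}N(j_1+j_2+L\tau+n)\le\frac CNK^2\tau^2(1+|\zeta|).
\]
Altogether, $|\cK-\kappa_\zeta|\le C(K^{-1}+N^{-1/2})(1+|\zeta|)$. We fix $N$ so that \eqref{close} holds for all large $K$. This determines $R$ and $C_N$.

\smallskip
\emph{Step 3: summation over the modes.} The operators $\Pi$ and $W$ commute with $\pa_r$ and $\Lambda$. By \eqref{eqv}, the function $w=\Pi Wv$ of the variable $s$ solves the equation in \eqref{odeeq}, with
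\[
g_0=K^{-2}\Pi WG_0,\qquad g_1=K^{-1}\Pi WG_1,\qquad g_2=K^{-1}\Pi WG_2,\qquad E=\|\Pi W\mathbf v\| .
\]
For $\eps_0$ small and $K_0$ large, \eqref{estG} gives $\sum_i|g_i|\le\eps\|W\mathbf v\|+\|Wf\|$. Thus Lemma \ref{ode} applies with $F=\|(1-\Pi)W\mathbf v\|+\|Wf\|$.

Since $\sum_\nu e^{-|\nu|_*}<\infty$ and $L\ge2p\phi$ on $[-A,A]$, we obtain from \eqref{sizes}
\begin{gather*}
\sum_{\nu_0}|w|^2\ge\|v\|^2,\qquad\sum_{\nu_0}E^2\le C\|\mathbf v\|^2\le Ce^{-2\tau\phi},\\
\sum_{\nu_0}F^2\le Ce^{-L\tau}\|\mathbf v\|^2+C\|f\|^2\le Ce^{-2p\tau\phi}.
\end{gather*}
Summing \eqref{odeest} over $\nu_0$, we find that the $L^2$ norm of $u$ in the shell $\{|r-r_0|\le\gamma/K\}$ is at most $Ce^{-(1+\gamma)\tau}$. In the same shell $|Pu|\le Ce^{-(1+\gamma)\tau}$, by the choice of $\gamma$. The conclusion follows from \eqref{interior}, with $d$ a small multiple of $1/K$.
\end{proof}

\subsection{Propagation of zeros}

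To apply Proposition \ref{gain}, we touch the size of the solution from above with the barriers in \eqref{hyp}.

\begin{prop}\label{tubes}
Assume \eqref{small}, with $R,\eps_0$ as in Proposition \ref{gain}, and let $u$ solve \eqref{local} in a neighborhood of $T_3$. If $u=0$ in $T_1$, then $u=0$ in $T_2$.
\end{prop}

\begin{proof}
Suppose not, and let $r_1\in[1,2)$ be the largest number such that $u=0$ in $T_{r_1}$. For small $x\ge0$ put
\[
U(x)=\max_{T_{r_1+x}}\big(|u|+|\nabla_Hu|\big),\qquad\widetilde U(x)=\max_{T_{r_1+x}}\big(|u|+x|\nabla_Hu|\big).
\]
These functions are continuous and nondecreasing, and they vanish only at $x=0$. We first show that
\begin{equation}\label{flat}
U(x)=O(x^j)\quad\text{as }x\to0,\text{ for every }j .
\end{equation}

In the shell $1/2\le r\le3$, the field $\pa_r$ is horizontal with bounded length, and $|\nabla_Hr|$ is bounded. Hence there are $C_1,C_2\ge1$ such that, for small $x$ and $\xi\in T_{r_1+x}\setminus T_{r_1}$, the ball $B_{C_1x}(\xi)$ lies in $T_{r_1+C_2x}$ and contains a ball of radius $x/C_1$ lying in $T_{r_1}$.

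Assume that $\widetilde U(C_2x_k)\le C\widetilde U(x_k)$ along a sequence $x_k\to0$. Let $\xi_k\to\xi_\infty$ be points at which $\widetilde U(x_k)$ is attained, and let
\[
u_k(\xi)=u(\xi_k\circ\delta_{x_k}\xi)/\widetilde U(x_k).
\]
The functions $u_k$ and $\nabla_Hu_k$ are bounded in $B_{C_1}(0)$. Since $|Pu|\le C(|u|+|\nabla_Hu|)$, the rescaled right-hand sides $x_k^2Pu/\widetilde U(x_k)$ are $O(x_k)$. So a subsequence converges locally uniformly to a solution of
\[
\Delta_Hu_\infty+\sum_{i,j}a_{ij}(\xi_\infty)X_iX_ju_\infty=0
\]
which vanishes in a ball. This operator is a sum of squares of analytic vector fields satisfying H\"ormander's condition, so $u_\infty=0$ by Bony's theorem \cite{Bony}. Then \eqref{interior} contradicts $|u_k(0)|+|\nabla_Hu_k(0)|=1$. Thus $\widetilde U(x)=o(\widetilde U(C_2x))$, and iteration gives \eqref{flat}.

\smallskip
Now fix $x_*\in(0,2-r_1)$ with $U(x_*)\le1/e$, and put $\psi=\log(1/U)\ge1$ on $(0,x_*]$. Since $\psi(x)\to\infty$ as $x\to0$, the function $2^kx+\log\psi(x)$ attains its minimum at some $x_k\in(0,x_*]$. For each fixed $x$ we have $x_k\le x+2^{-k}\log\psi(x)$, so $x_k\to0$. With $\tau_k=\psi(x_k)$, minimality reads
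\[
U(x)\le\exp\big(-\tau_ke^{-2^k(x-x_k)}\big)\quad\text{for }0<x\le x_* .
\]
In particular $U(x)<U(x_k)$ for $x<x_k$, so the maximum $U(x_k)=e^{-\tau_k}$ is attained on $\{r=r_1+x_k\}$. For large $k$, Proposition \ref{gain} applies with $K=2^k$, $\tau=\tau_k$ and $r_0=r_1+x_k$. It gives $e^{\gamma\tau_k}\le C2^{(n+2)k}$, that is,
\begin{equation}\label{linear}
\tau_k\le Ck .
\end{equation}

Comparing $x_k$ with the competitor $x_{k+1}$, we get $x_k-x_{k+1}\le2^{-k}\log\tau_{k+1}$. We sum these inequalities from $k$ to infinity and use \eqref{linear}, obtaining $x_k\le C2^{-k/2}$. By \eqref{flat}, this forces $\tau_k/k\to\infty$, in contradiction with \eqref{linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that every point of $\Omega$ has a neighborhood $O$ with the following property: if $u$ vanishes in a nonempty open subset of $O$, then it vanishes in $O$. Indeed, the interior of the zero set of $u$ is then closed in $\Omega$.

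By the analytic Darboux theorem, there are coordinates centered at the given point in which $\theta=\dd t+\frac12\sum_j(y_j\dd x_j-x_j\dd y_j)$. The fields $X_i$ span the horizontal distribution, and $\theta\wedge(\dd\theta)^n$ is a constant multiple of Lebesgue measure. The Levi metric is compatible with $\dd\theta$. So, after a linear symplectic change of $z$, and up to a constant factor,
\[
\Delta_b=\Delta_H+\sum_{i,j}X_i(a_{ij}X_j\,\cdot\,),\qquad a_{ij}=a_{ji}\ \text{ analytic},\quad a_{ij}(0)=0 .
\]
Thus \eqref{ineq} has the form \eqref{local}. The function $\xi\mapsto u(\xi_0\circ\delta_d\xi)$ solves an inequality of the same form, whose coefficients are $a_{ij}$, $dc_i$ for $i\geq1$, and $d^2c_0$, evaluated at $\xi_0\circ\delta_d\xi$. They satisfy \eqref{small} when $d$ is small and $\xi_0$ lies in a small ball $O$ about the origin.

Suppose that $u$ vanishes in a nonempty open subset of $O$. For every small $d$, the set
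\[
\{\xi_0\in O:\ u=0\text{ in }\xi_0\circ\delta_dT_1\}
\]
is nonempty and closed in $O$. It is open by Proposition \ref{tubes}, since $T_2$ is a neighborhood of $T_1$. Hence it equals $O$. Letting $d\to0$, we conclude that $u(\xi_0)=0$ for all $\xi_0\in O$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor}]
In (i), the constant value $c$ satisfies $f(c)=0$. Hence $|\Delta_b(u-c)-f'(c)(u-c)|\le C|u-c|^{4/3}$ locally, and Theorem \ref{main} applies.

In (ii), let $u$ be the map and $c$ its constant value. In coordinates of the target centered at $c$, the equation reads $\Delta_bu^i+\sum_{j,k}\Gamma^i_{jk}(u)\langle\nabla_bu^j,\nabla_bu^k\rangle=0$, where $\Gamma^i_{jk}$ are the Christoffel symbols. So \eqref{ineq} holds with $p=2$ near every point of $u^{-1}(c)$. By Theorem \ref{main}, the interior of $u^{-1}(c)$ is closed in $\Omega$.

In (iii), inequality \eqref{ineq} holds locally with $p=1+2/n\ge4/3$.
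\end{proof}

For the nonexistence result we compare the solution with its dilates or translates. This replaces the boundary identities of Poho\v{z}aev and of Esteban and Lions \cite{EL}, which would require regularity at characteristic points. A related use of dilates as test functions appears in \cite{ROS}.

\begin{proof}[Proof of Theorem \ref{nonex}]
There is a one-parameter group $\Phi_s$ of dilations or of left translations such that $\Phi_s\Omega\subset\Omega$ for $s>0$, and whose generator points strictly into $\Omega$ at some $\xi_0\in\pa\Omega$. For a half-space $\{a\cdot z>c\}$ we take the left translations by $(sa,0)$, and for the other half-spaces those by $(0,\pm s)$. For a bounded domain we take $\Phi_s=\delta_{e^{-s}}$, and the divergence theorem provides $\xi_0$.

Extend $u$ by zero. Let $u_s=u\circ\Phi_{-s}$, multiplied by $e^{ns}$ in the case of dilations, and let $q=2+2/n$. Then $u_s\in S^1_0(\Omega)$ has the same energy and the same $L^q$ norm as $u$. Testing the equation with $w_s=u_s-u$, we obtain
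\begin{align*}
\int|\nabla_Hw_s|^2&=-2\int|u|^{q-2}uw_s=\frac2q\int\big(|u+w_s|^q-|u|^q-q|u|^{q-2}uw_s\big)\\
&\le C\int\big(|u|^{q-2}w_s^2+|w_s|^q\big).
\end{align*}
As $s\to0$ we have $w_s\to0$ in $S^1_0$, so the last term can be absorbed by the Folland--Stein inequality \cite{FS}. Thus, for small $s$,
\begin{equation}\label{diff}
\int|\nabla_Hw_s|^2\le C\int|u|^{q-2}w_s^2 .
\end{equation}

We claim that $\|\nabla_Hw_s\|_{L^2}=O(s)$. Otherwise $\|\nabla_Hw_s\|_{L^2}/s\to\infty$ along a sequence. Since $\int w_s\varphi=O(s)$ for every test function $\varphi$, the functions $\hat w_s=w_s/\|\nabla_Hw_s\|_{L^2}$ tend to zero weakly, and hence in $L^2_{\rm loc}$. Then $\hat w_s^2\rightharpoonup0$ in $L^{q/2}$. As $|u|^{q-2}$ belongs to the dual space, this contradicts \eqref{diff}. Since $u_s=0$ outside $\Phi_s\Omega$, the claim yields
\[
\int_{\Omega\setminus\Phi_s\Omega}|\nabla_Hu|^2\le Cs^2 .
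\]

Let $O$ be a small ball about $\xi_0$. By transversality, the points of $\Omega\cap O$ within Euclidean distance $\eps$ of $\pa\Omega$ lie in $\Omega\setminus\Phi_{C\eps}\Omega$. They form a set of measure $O(\eps)$. For $\varphi\in C_c^\infty(O)$, we test the equation with $\varphi\chi_\eps$, where $\chi_\eps=\min\{1,(2\eps^{-1}\operatorname{dist}(\cdot,\Omega^c)-1)_+\}$. By the Cauchy--Schwarz inequality,
\[
\Big|\int\varphi\,\nabla_Hu\cdot\nabla_H\chi_\eps\Big|\le C\eps^{-1}\cdot\eps^{1/2}\cdot\eps\to0 .
\]
Hence $u$ is a weak solution of \eqref{yamabe} in the domain $\Omega\cup O$.

Weak solutions are locally bounded by Moser iteration (see \cite{GV}), and then $u$ and $\nabla_Hu$ are continuous \cite{FS}. Since $u=0$ in $O\setminus\overline\Omega$, Corollary \ref{cor}(iii) gives $u=0$.
\end{proof}

\section{Further remarks and open problems}\label{sec open}

By Theorem \ref{nonex}, when $n\le6$ no profile in the decomposition of Palais--Smale sequences of \cite[Theorem 1.3]{PPT} can be a solution in a half-space.

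Corollary \ref{cor}(i) compares a solution with a constant. It does not extend to two arbitrary solutions.

\begin{example}
By \cite{Bahouri}, in a ball of $\mathbb H^1$ there are smooth functions $V$ and $w\not\equiv0$ such that $\Delta_Hw=Vw$ and $w$ vanishes in an open set. The coordinates of $\xi$ are $\Delta_H$-harmonic. Therefore $(\xi,w)$ and $(\xi,0)$ are distinct solutions of the smooth autonomous system
\[
\Delta_Hu_1=0,\qquad\Delta_Hu_2=V(u_1)u_2,
\]
and they agree in an open set. The same example shows that the analyticity of $V_0$ cannot be dropped in Theorem \ref{main}.
\end{example}

Three questions about \eqref{ineq} are left open. The first is the endpoint $p=p_*$. The second is the strong UCP, in which the solution is only assumed to vanish to infinite order at a point. The third is whether the threshold is smaller for real scalar solutions, since those in Theorem \ref{sharp} are vector valued.

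Finally, for $n\ge7$ we have $1+2/n<p_*$. By Theorem \ref{sharp}, an argument which uses only the size of the nonlinearity, and which applies to systems, cannot prove the UCP for \eqref{yamabe} in these dimensions. We nevertheless expect the following to hold.

\begin{conjecture}
For $n\ge7$, a real solution of \eqref{yamabe} in a domain of $\Hn$ which vanishes in a nonempty open set vanishes identically.
\end{conjecture}

The proof of Theorem \ref{nonex} uses the restriction on $n$ only in its last line, so the conjecture would extend that theorem to all dimensions.

\end{document}
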